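\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\Spoly}{\mathcal{S}_{\textup{poly}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\half}{\tfrac12}

\begin{document}

\begin{abstract}
We determine, up to a factor bounded in probability, how large several $L$-functions can be at one and the same point of a typical interval of bounded length on the critical line. For $k$ distinct primitive Dirichlet $L$-functions at height $T$ the answer is
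$(\log T)^{1/\sqrt k}(\log\log T)^{-(k+2)/(4\sqrt k)}$.
The lower bound is unconditional for every $k$, and the upper bound is unconditional for $k\le3$. Under the Riemann Hypothesis we obtain both bounds for any number of functions from the Selberg class with polynomial Euler product satisfying Selberg's orthonormality condition. We also obtain, unconditionally, the Fyodorov--Hiary--Keating size of the local maximum for the Dedekind zeta-functions of quadratic and cyclic cubic fields.
\end{abstract}

\title{Joint extreme values of $L$-functions in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Much of the work on extreme values of the Riemann zeta-function concerns its maximum over a long segment. For fixed $\sigma\in(1/2,1)$, Montgomery \cite{Mo} showed that $\log|\zeta(\sigma+\ii t)|$ reaches the size $(\log T)^{1-\sigma}/(\log\log T)^{\sigma}$ for some $t\le T$. On the critical line, Soundararajan's resonance method \cite{So1} gives the size $\sqrt{\log T/\log\log T}$, and Bondarenko and Seip \cite{BS} gained a further factor $\sqrt{\log\log\log T}$. Aistleitner and Pa\'nkowski \cite{AP} applied the resonance method to general $L$-functions. None of these results is matched by an upper bound, even under the Riemann Hypothesis.

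In short intervals much more can be said. Fyodorov, Hiary and Keating \cite{FHK} conjectured, among other things, that for $t$ chosen uniformly from $[T,2T]$ the difference
\begin{equation}\label{fhk}
\max_{|h|\le1}\log|\zeta(\half+\ii t+\ii h)|-\Big(\log\log T-\frac34\log\log\log T\Big)
\end{equation}
is bounded in probability. The leading term was obtained by Najnudel \cite{Na} under the Riemann Hypothesis and by Arguin, Belius, Bourgade, Radziwi\l\l\ and Soundararajan \cite{ABBRS} unconditionally. Harper \cite{Ha2} proved an upper bound with the correct second term. Finally, Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2} proved that \eqref{fhk} is bounded in probability.

We study this problem for several $L$-functions at once. Recall that the class $\Spoly$ consists of the Dirichlet series $L(s)=\sum a_L(m)m^{-s}$ with the following properties.
\begin{enumerate}[(i)]
\item We have $a_L(m)\ll_\epsilon m^\epsilon$ for every $\epsilon>0$.
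\item For some integer $l\ge0$, the function $(s-1)^lL(s)$ is entire of finite order.
\item The function $\Phi(s)=L(s)Q^s\prod_j\Gamma(\lambda_js+\mu_j)$ satisfies $\Phi(s)=\omega\overline{\Phi(1-\bar s)}$, for some $Q,\lambda_j>0$, $\Re\mu_j\ge0$ and $|\omega|=1$.
\item For $\Re s>1$ we have $L(s)=\prod_pL_p(s)$, where
\[
L_p(s)=\prod_{l=1}^{r_L}\Big(1-\frac{\nu_{L,l}(p)}{p^s}\Big)^{-1}=\exp\Big(\sum_{m\ge1}\frac{b_L(p^m)}{p^{ms}}\Big).
\]
\end{enumerate}
These properties imply $|\nu_{L,l}(p)|\le1$ (see \cite[Lemma 2.2]{St}). We assume throughout that $L_1,\dots,L_k\in\Spoly$ satisfy Selberg's orthonormality condition in the form
\begin{equation}\label{soc}
\sum_{p\le x}a_{L_i}(p)\overline{a_{L_{i'}}(p)}=\one_{i=i'}\,\kappa_i\operatorname{Li}(x)+O\Big(\frac{x}{\log^2x}\Big),\qquad\kappa_i>0.
\end{equation}

The work of Bombieri and Hejhal \cite{BH} suggests that such functions behave independently. Mahatab, Pa\'nkowski and Vatwani \cite{MPV} showed, under a zero-density hypothesis, that they take extreme values at nearby points of $[\sigma+\ii T,\sigma+2\ii T]$. Large values at a common point of such a long segment were later found by Inoue and Li \cite{IL}, Heap and Li \cite{HL} and Sourmelidis \cite{Sou}, the last two papers treating the critical line. In \cite{MPV} it was also asked when two $L$-functions are likely to take large values close to each other, in the spirit of \cite{ABBRS,Ha2,Na}. We answer this question for values at a common point, with the precision of \eqref{fhk}. To our knowledge, even the leading order was not known for $k\ge2$.

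Fix positive numbers $\alpha_1,\dots,\alpha_k$ with $\sum_i\alpha_i^2/\kappa_i=1$, and put
\[
\mathcal M(t)=\max_{|h|\le1}\ \min_{1\le i\le k}\frac{\log|L_i(\half+\ii t+\ii h)|}{\alpha_i},\qquad
m_k(T)=\log\log T-\frac{k+2}{4}\log\log\log T.
\]
We consider the two assertions
\begin{align}
\lim_{y\to\infty}\limsup_{T\to\infty}\frac1T\meas\{t\in[T,2T]:\mathcal M(t)<m_k(T)-y\}&=0,\label{lower}\\
\lim_{y\to\infty}\limsup_{T\to\infty}\frac1T\meas\{t\in[T,2T]:\mathcal M(t)>m_k(T)+y\}&=0.\label{upper}
\end{align}
Our first theorem is unconditional. In it, $\zeta(s)$ counts as a primitive Dirichlet $L$-function, and \eqref{soc} follows from the prime number theorem for arithmetic progressions.

\begin{theorem}\label{thm1}
Let each $L_i$ be a product of $\kappa_i\ge1$ primitive Dirichlet $L$-functions, all $\kappa_1+\dots+\kappa_k$ factors being distinct. Then \eqref{lower} holds. If $\alpha_1+\dots+\alpha_k<2$, then \eqref{upper} holds as well. The last condition is always satisfied when $\kappa_1+\dots+\kappa_k\le3$.
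\end{theorem}

\begin{theorem}\label{thm2}
Let $L_1,\dots,L_k\in\Spoly$ satisfy \eqref{soc} and the Riemann Hypothesis. Then both \eqref{lower} and \eqref{upper} hold.
\end{theorem}

Let us look at some cases of Theorem \ref{thm1}. For two distinct primitive characters it gives
\[
\max_{|h|\le1}\ \min_{i=1,2}|L(\half+\ii t+\ii h,\chi_i)|\asymp_\epsilon\Big(\frac{\log T}{\log\log T}\Big)^{1/\sqrt2}
\]
for all $t\in[T,2T]$ outside a set of measure $\epsilon T$. Next, take two or three primitive characters and exponents $c_i>0$. The proportion of $t$ for which some $|h|\le1$ satisfies $|L(\half+\ii t+\ii h,\chi_i)|\ge(\log T)^{c_i}$ for all $i$ tends to $1$ if $\sum c_i^2<1$, and to $0$ otherwise. For four characters, the theorem gives both bounds for every choice of the $\alpha_i$ except $\alpha_1=\dots=\alpha_4$. Finally, taking $k=1$ and $L_1=\zeta_K$, where $K$ is abelian of degree $g\le3$, we obtain in the same sense
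\[
\max_{|h|\le1}|\zeta_K(\half+\ii t+\ii h)|\asymp_\epsilon\bigg(\frac{\log T}{(\log\log T)^{3/4}}\bigg)^{\sqrt g}.
\]

The vector of the $\log|L_i|$ behaves like a branching random walk in $\mathbb R^k$. The constant $(k+2)/4$ is the sum of the usual $3/4$ and of $1/4$ for each direction transverse to the target. The same constant occurs in the first passage problem for branching random walks studied in \cite{BCMZ,BZ}. From \cite{ABR1,ABR2} and \cite{Ha2} we take the general plan, namely barriers, the approximation of indicator functions by Dirichlet polynomials, and the use of a twisted fourth moment.

Two further difficulties arise when $k\ge2$. First, the one-dimensional barrier loses a factor $\log\log\log T$ in the first moment, so we use a barrier that depends on the transverse position of the walk. Second, it is no longer enough to find a large value of each $L_i$ somewhere near a large value of its Dirichlet polynomial, since these points might be different. We show that, conditionally on the whole path of the walk, each $L_i$ is comparable with its short Euler product on \emph{most} of an interval of length $\asymp1/\log T$. This fact and the upper bound both follow from one moment estimate, Lemma \ref{lem:moment}.

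The restriction $\sum\alpha_i<2$ comes from having only a fourth moment at our disposal, and we do not know how to remove it unconditionally. We do not obtain a limit law or sharp tail bounds, and our results do not improve those for the maximum over the whole of $[T,2T]$.

\section{Auxiliary lemmas}

We prove the two theorems together. By a \emph{component} we mean one of the primitive Dirichlet factors in Theorem \ref{thm1}, and one of the $L_i$ in Theorem \ref{thm2}. The letter $L$ always denotes a component. Put
\[
v=(\alpha_i/\sqrt{\kappa_i})_{i\le k},\qquad \varsigma=\alpha_1+\dots+\alpha_k,\qquad\lambda=\frac{k+2}4,
\]
so that $|v|=1$. In Theorem \ref{thm1} let $A=4$. In Theorem \ref{thm2} fix an even integer $A$ with $A\min_i\kappa_i>2\varsigma$.

Let $\tau$ be uniform on $[T,2T]$, with probability $\PP$ and expectation $\EE$. Let $r$ be a sufficiently large integer, which is fixed as $T\to\infty$, and put
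\[
n=\lfloor\log\log T\rfloor,\qquad N=n-r,\qquad d_j=\min(j,n-j),\qquad K_j=\lfloor e^{9(n-j)/10}\rfloor.
\]
The constants $c,C>0$ and the implied constants may depend on the $L_i$ and the $\alpha_i$. They do not depend on $r$ unless this is indicated.

For $r<j\le N$ let $B_j$ be the block of primes with $e^{j-1}<\log p\le e^j$. For a component $L$, which we suppress in the notation, write
\[
P_j(s)=\sum_{p\in B_j}\frac{a_L(p)}{p^s},\qquad\mathcal L_j(s)=\prod_{p\in B_j}L_p(s)=\exp\big(P_j(s)+R_j(s)\big),
\]
where $R_j$ collects the higher prime powers. The steps of our walk are the vectors
\[
Y_j(t)=\Big(\kappa_i^{-1/2}\Re\sum_{p\in B_j}a_{L_i}(p)p^{-1/2-\ii t}\Big)_{i\le k}\in\mathbb R^k .
\]
Their local size is measured by
\[
Z_j(t)=C_0\sum_L\bigg(|P_j(\half+\ii t)|+e^{-j}\int_{e^{j-1}}^{e^j}\Big|\sum_{p\in B_j,\ \log p\le u}a_L(p)p^{-1/2-\ii t}\Big|\,du\bigg),
\]
where $C_0$ is fixed so that $|Y_j|\le Z_j$. By partial summation, $Z_j(t+u)\le3Z_j(t)$ for real $|u|\le e^{-j}$, and
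\begin{equation}\label{ps}
\sum_{p\in B_j}a_L(p)p^{-1/2-\ii t}g(\log p)\ll Z_j(t)\big(\sup|g|+e^j\sup|g'|\big)
\end{equation}
for $g\in C^1[e^{j-1},e^j]$. Hence, for $s=\half+\ii t$ and complex $|z|\le e^{-j}$,
\begin{equation}\label{cont}
P_j(s+z)-P_j(s)\ll e^j|z|Z_j(t),\qquad R_j(s+z)-R_j(s)\ll e^j|z|,\qquad R_j(s)\ll1,
\end{equation}
the last two estimates being trivial.

We write $\EX$ for the expectation after the $p^{-\ii\tau}$ have been replaced by independent random variables $X(p)$, uniform on the unit circle. A sum $F=\sum c(a,b)(a/b)^{-\ii\tau}$ over coprime $a,b\le\Lambda$ is called a polynomial of length $\Lambda$. If $F\ge0$, then $|c(a,b)|\le\EX F$, and termwise integration gives
\begin{equation}\label{transfer}
\EE F=(1+O(T^{-1/2}))\,\EX F\qquad(\Lambda\le T^{1/10}).
\end{equation}
A product over $j$ of polynomials of degree $O(K_j)$ in the $p^{\pm\ii\tau}$, $p\in B_j$, has length $T^{O(e^{-r/10})}$. We also recall that for $\xi=\sum c_pX(p)$ with $\sum|c_p|^2\ll1$,
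\begin{equation}\label{subg}
\EX|\xi|^{2q}\le(Cq)^q\qquad(q=1,2,\dots).
\end{equation}

The higher prime powers are harmless. The cubes and higher powers converge absolutely. By Sobolev's inequality and \eqref{transfer}, the maximum over $|h|\le1$ of the contribution of the squares to $R_j(\half+\ii\tau+\ii h)$ has mean square $\ll\sum_{p\in B_j}p^{-2}\log^2p$. Therefore
\begin{equation}\label{powers}
\EE R^*\ll1,\qquad\text{where}\quad R^*=\sum_L\sum_{r<j\le N}\max_{|h|\le1}|R_j(\half+\ii\tau+\ii h)|.
\end{equation}

Let $\gamma$ be the centred Gaussian measure on $\mathbb R^k$ with covariance $\frac12\mathrm{Id}$; we use the same letter for its products. Tile $\mathbb R^k$ by half-open cubes of side $d_j^{-5}$. The cubes contained in the ball $|x|\le2d_j^2$ are called \emph{$j$-cells}. A $j$-cell $I$ has $\gamma(I)\ge\exp(-5d_j^4)$. Our first two lemmas are versions of the Gaussian comparison in \cite{ABR1,ABR2}.

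\begin{lemma}\label{lem:sandwich}
Let $d=d_j$. Suppose either that $Y=Y_j(\tau+h)$ and $I$ is a $j$-cell, or that $Y=(Y_j(\tau+h),Y_j(\tau+h'))$ with $d^7e^{-j}\le|h-h'|\le2$ and $I$ is a product of two $j$-cells. Then there are real polynomials $H^-\le\one_I\le H^+$ of degree at most $2d^{27}$ such that
\[
\EX H^\pm(Y)=(1+O(d^{-2}))\gamma(I),\qquad\EX H^+(Y)^2\ll1.
\]
\end{lemma}

\begin{proof}
Let $I^\pm$ be the cubes of side $d^{-5}\pm d^{-7}$ concentric with $I$. Let $g^\pm$ be the convolution of $\one_{I^\pm}$ with the Gaussian density of covariance $d^{-20}\mathrm{Id}$. Then $g^-\le\one_I\le g^+$ up to errors $O(e^{-cd^6})$. In the Fourier integral for $g^\pm(x)$ we may restrict to frequencies $|\xi|\le d^{13}$ with the same error. We then replace $e^{\ii\xi\cdot x}$ by its Taylor polynomial of degree $2q-1$, where $q=d^{27}$. This gives real polynomials $Q^\pm$, and the sum of all the errors is at most
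\[
\rho(x)=e^{-d^5}+d^C\frac{(d^{13}|x|)^{2q}}{(2q)!}.
\]
Put $H^\pm=Q^\pm\pm\rho$. Then $H^-\le\one_I\le H^+$ and $|H^\pm-g^\pm|\le2\rho$. By \eqref{subg} we have $\EX\rho(Y)^2\ll e^{-2d^5}$. This proves the last assertion, and it remains to evaluate $\EX g^\pm(Y)$.

By \eqref{soc} and partial summation, the covariance of the $i$-th coordinate of $Y_j(\tau+h)$ and the $i'$-th coordinate of $Y_j(\tau+h')$ under $\EX$ is
\[
\frac{\one_{i=i'}}2\int_{e^{j-1}}^{e^j}\cos((h-h')u)\frac{du}u+O(e^{-j}).
\]
Thus in both cases $Y$ has covariance $\frac12\mathrm{Id}+O(d^{-7})$. By Lindeberg's replacement argument, $Y$ may be replaced in $\EX g^\pm(Y)$ by a Gaussian vector with the same covariance, with an error $\ll d^{30}\sum_{p\in B_j}p^{-3/2}\ll e^{-d^5}$. On the cube of side $d^{-5}+2d^{-7}$ concentric with $I$, the density of this vector and the density of $\gamma$ are equal to one and the same constant, up to factors $1+O(d^{-3})$. Up to $O(e^{-cd^6})$, both $g^\pm$ lie between the indicators of the concentric cubes of side $d^{-5}\pm2d^{-7}$. Since $\gamma(I)\ge e^{-10d^4}$, the lemma follows.
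\end{proof}

Let $r\le J\le N$, and let $\II=(I_j)_{r<j\le J}$ be a sequence in which $I_j$ is a $j$-cell. Put $\gamma(\II)=\prod\gamma(I_j)$. For $|h|\le1$ let $\II(h)$ be the event that $Y_j(\tau+h)\in I_j$ for all these $j$. Let $H_j^\pm$ be the corresponding polynomials from Lemma \ref{lem:sandwich}, evaluated at $Y_j(\tau+h)$. Let $\EX_\II$ denote the expectation obtained by weighting $\EX$ with $\prod_j(H_j^+/\EX H_j^+)$. By \eqref{transfer},
\begin{equation}\label{condtransfer}
\EE[\one_{\II(h)}F]\ll\gamma(\II)\,\EX_\II F
\end{equation}
for every polynomial $F\ge0$ of length $T^{1/15}$.

The blocks are independent under $\EX_\II$. Put $\delta_j=d_j^4$ for $j\le J$ and $\delta_j=0$ for $j>J$. If $\xi$ is as in \eqref{subg} and is supported on $B_j$, then by the Cauchy--Schwarz inequality the weighted probability that $|\xi|>z$ is $\ll\exp(5\delta_j-cz^2)$. Hence $\EX_\II|\xi|^{2q}\le(C(\delta_j+q))^q$. By Jensen's inequality, $Z_j^{2q}$ is at most $C^q$ times an average of such powers $|\xi|^{2q}$. Expanding the exponential, we deduce that for every real $u$,
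\begin{equation}\label{expZ}
\EX_\II\,e^{\theta Z_j(\tau+u)}\le e^{C\theta d_j^2}\qquad(0\le\theta\ll1).
\end{equation}

\begin{lemma}\label{lem:paths}
The following estimates hold uniformly for $h,h'\in[-1,1]$.
\begin{enumerate}[(a)]
\item We have $\PP(\II(h))=(1+O(1/r))\gamma(\II)$.
\item Let $J=N$ and $r\le b\le N$, and let $\II'=(I'_j)_{b<j\le N}$ be another sequence of cells. If $|h-h'|\ge d_j^7e^{-j}$ for all $b<j\le N$, then
\[
\PP(\II(h)\cap\II'(h'))\le(1+O(1/r))\gamma(\II)\gamma(\II').
\]
\item For real $u$ and integers $q_j\ge0$ with $\sum e^jq_j\le e^n/20$, we have
\[
\EE\Big[\one_{\II(h)}\prod_{r<j\le N}Z_j(\tau+u)^{2q_j}\Big]\ll\gamma(\II)\prod_{r<j\le N}(C(\delta_j+q_j))^{q_j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\prod_jH_j^+-\sum_j(H_j^+-H_j^-)\prod_{l\ne j}H_l^+\le\one_{\II(h)}\le\prod_jH_j^+.
\]
Since $\sum d_j^{-2}\ll1/r$, part (a) follows from \eqref{transfer} and Lemma \ref{lem:sandwich}. For (b) we use the same upper bound, with the majorant of $I_j\times I_j'$ when $j>b$. Part (c) follows from Jensen's inequality as above and from \eqref{condtransfer}.
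\end{proof}

We now compare a component $L$ with its Euler product. Write $1/\mathcal L_j(s)=\sum\mu_j(m)m^{-s}$, and let $M_j(s)$ be the part of this sum with $\Omega(m)\le K_j$. For $s=\half+\ii t$ and $|z|=e$ we have $\sum\mu_j(m)z^{\Omega(m)}m^{-s}=\exp(-zP_j(s)+O(1))$. Cauchy's estimate therefore gives
\begin{equation}\label{moll}
\mathcal L_j(s)M_j(s)-1\ll\exp(CZ_j(t)-K_j).
\end{equation}
Our mollifier is
\[
M_{\le J}(s)=\prod_{\log p\le e^r}L_p(s)^{-1}\prod_{r<j\le J}M_j(s).
\]
The first product has modulus $\asymp_r1$ on the critical line.

Fix an even smooth function $\psi\ge0$, supported in $[-\frac1{100},\frac1{100}]$, with $\int\psi=1$ and $\psi(0)>0$, such that
\[
\Psi(z):=\int e^{zx}\psi(x)\,dx\ll\exp\big(|\Re z|/100-|z|^{1/2}\big).
\]
A bump function of Gevrey order $3/2$ has this decay.

The next lemma is the main arithmetic input. In the conditional case its proof follows the ideas of Soundararajan \cite{So2} and Harper \cite{Ha1}. In the unconditional case we reach the fourth moment through a second moment with a long twist, as is done for the third moment in \cite{BCR}. Twisted fourth moments of Dirichlet $L$-functions also appear in recent work of Hagen \cite{Hag}.

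\begin{lemma}\label{lem:moment}
Let $\II=(I_j)_{r<j\le J}$, $|h|\le1$ and $|u|\le\sqrt T$. Then, with $s=\half+\ii(\tau+u)$,
\[
\EE\big[\one_{\II(h)}|L(s)M_{\le J}(s)|^A\big]\ll_r\exp(C(n-J)^3)\,\gamma(\II).
\]
\end{lemma}

\begin{proof}
Write $t=\tau+u$ and $Z_j=Z_j(t)$.

\emph{The case of Theorem \ref{thm1}.} Let $L(s)=L(s,\chi)$, with $\chi$ primitive modulo $q$. We use the following theorem of Wu \cite[Theorem 1.1]{Wu}, which for $q=1$ is due to Bettin, Chandee and Radziwi\l\l\ \cite{BCR}. If $\vartheta<17/33$ and $B(s)=\sum_{m\le T^\vartheta}\chi(m)c_mm^{-s}$ with $c_m\ll1$, then
\begin{equation}\label{wu}
\frac1T\int_T^{2T}|LB(\half+\ii t)|^2dt=\frac{\varphi(q)}q\sum_{(ab,q)=1}\frac{c_a\overline{c_b}}{[a,b]}\Big(\log\frac{T(a,b)^2}{ab}+C_q\Big)+O(T^{-\eta}),
\end{equation}
where $\eta=\eta(\vartheta)>0$ and $C_q$ is a constant. We take $\vartheta=0.515$.

Let $L^*(s)=\prod_{p\le T}L_p(s)$. For $x\asymp1$ and $l\in\{0,1\}$ put
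\begin{equation}\label{D}
D_{x,l}(s)=\frac1{2\pi\ii}\int_{(e^{-n})}L^*(s+w)(x\sqrt T)^w\Psi(e^nw)\frac{dw}{w^l}.
\end{equation}
This is a Dirichlet polynomial of length $\ll T^{0.51}$ whose $m$-th coefficient is a bounded multiple of $\chi(m)$. The approximate functional equation with this weight reads
\[
L(s)=D_{1,1}(s)+\epsilon(t)\overline{D_{x,1}(s)}+O(T^{-1/4}),\qquad x=\frac{qt}{2\pi T},\quad|\epsilon(t)|=1.
\]
Since $x\,\partial_xD_{x,1}=D_{x,0}$, Sobolev's inequality in $x$ removes the dependence of $x$ on $t$. Put
\[
F=\prod_{r<j\le J}H_j^+|M_j(s)|^4 .
\]
This polynomial has length $\Lambda=T^{O(e^{-r/10})}$, involves no prime dividing $q$, and has $\EX F=T^{o(1)}$ by \eqref{expZ} and \eqref{moll}. Also $\gamma(\II)\ge\exp(-5n^5)$, so errors of size $O(T^{-c})$ are negligible. It is therefore enough to bound $\EE[F|D(s)L(s)|^2]$ for a fixed $D=D_{x,l}$.

By positivity we may extend the range of $t$ to $[T/2,4T]$ and use \eqref{wu} on three dyadic intervals. Write $x_p=\chi(p)p^{-\ii t}$ for $p\nmid q$, and extend this multiplicatively. The main term of \eqref{wu} is a linear functional of $|B|^2$. For coprime $a,b$ it sends $x_a\overline{x_b}$ to
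\[
\frac{\varphi(q)}q\,\frac1{2\pi\ii}\oint_{|z|=e^{-n}}(e^{C_q}T)^z(ab)^{-1/2-z}\frac{dz}{z^2}.
\]
Here $(ab)^{-1/2-z}=\EX[x_a\overline{x_b}\,\Pi(z)]$, where
\[
\Pi(z)=\prod_{p\le T,\ p\nmid q}\ \sum_{m\in\mathbb Z}\frac{x_p^m}{p^{|m|(1/2+z)}}
=\prod_{p\le T,\ p\nmid q}\frac{1-p^{-1-2z}}{(1-x_pp^{-1/2-z})(1-\overline{x_p}p^{-1/2-z})}.
\]
By Mertens' theorem, $\Pi(z)\ll e^{-n}|L^*(s+z)L^*(s+\bar z)|$. By polarization, \eqref{wu} applies to each pair $D(s)\chi(a)a^{-s}$, $D(s)\chi(b)b^{-s}$ with $a,b\le\Lambda$. Summing over the terms of $F$ gives a total error $O(T^{-\eta}\Lambda^3\EX F)=O(T^{-c})$. Thus
\[
\EE[F|DL|^2]\ll\max_{|z|=e^{-n}}\EX\big[F|D(s)|^2|L^*(s+z)L^*(s+\bar z)|\big]+T^{-c}.
\]
By \eqref{D} and the Cauchy--Schwarz inequality, the expectation on the right is
\begin{equation}\label{wint}
\ll\gamma(\II)\int_{(e^{-n})}\EX_\II\Big[|L^*(s+w)^2L^*(s+z)L^*(s+\bar z)|\prod_{j\le J}|M_j(s)|^4\Big]e^{-|e^nw|^{1/2}}e^n|dw|.
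\end{equation}

The inner expectation factors. The primes with $\log p\le e^r$ contribute $O_r(1)$. The primes with $\exp(e^J)<p\le T$ contribute $\prod(1+O(1/p))\ll e^{C(n-J)}$. For $r<j\le J$ put $\theta_j=\min(1,e^j|w|)$. By \eqref{cont} and \eqref{moll}, the factor belonging to $B_j$ is at most
\[
\big(1+Ce^{CZ_j-K_j}\big)\exp\big(C\theta_j(1+Z_j+Z_j(t+\Im w))\big).
\]
By \eqref{expZ}, its expectation is at most $\exp(C\theta_jd_j^2)+\exp(Cd_j^2-K_j)$. Since $d_j\le n-j$, the product over $j$ is $\ll\exp(C(1+\log|e^nw|)^3)$. Hence \eqref{wint} is $\ll_re^{C(n-J)}\gamma(\II)$, as required.

\emph{The case of Theorem \ref{thm2}.} Under the Riemann Hypothesis we have, for $3\le x\le T$,
\begin{equation}\label{sound}
\log|L(s)|\le\Re\sum_{p^m\le x}\frac{b_L(p^m)}{p^{m(s+1/\log x)}}\,\frac{\log(x/p^m)}{\log x}+O\Big(\frac{\log T}{\log x}\Big).
\end{equation}
This is the Proposition of \cite{So2}, extended to general $L$-functions in \cite[Theorem 2.1]{Ch}. Its proof uses only the explicit formula, the Hadamard product and Stirling's formula, and so applies in $\Spoly$.

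Call $j$ \emph{huge} if $Z_j>e^{4(n-j)/5}$. Consider the event that $\iota$ is the first huge index, where $\iota=N+1$ means that there is none. We use \eqref{sound} with $\log x=e^{\iota-1}$ and remove the smoothing by \eqref{ps}. For the higher prime powers this costs $O(1)$. We obtain
\[
|L(s)|\ll_r\exp\Big(Ce^{n-\iota}+C\sum_{j<\iota}e^{j-\iota}Z_j\Big)\prod_{j<\iota}|\mathcal L_j(s)|.
\]
By \eqref{moll}, it follows that $|LM_{\le J}(s)|\ll_r\exp(Ce^{n-\iota})\Phi_1\Phi_2$, where
\[
\Phi_1=\exp\Big(C\sum_{j<\iota}e^{j-\iota}Z_j+C\sum_{J<j<\iota}(1+Z_j)\Big),\qquad\Phi_2=\prod_{\iota\le j\le J}|M_j(s)|.
\]
We need three estimates.

First, if $\iota\le N$, then Lemma \ref{lem:paths}(c) with $q_\iota=\lfloor e^{n-\iota}/20\rfloor$ gives
\[
\PP(\II(h),\ \iota\text{ is huge})\ll\exp(-c(n-\iota)e^{n-\iota})\gamma(\II).
\]

Second, \eqref{condtransfer}, \eqref{expZ} and \eqref{moll} give $\EE[\one_{\II(h)}\Phi_2^{3A}]\ll\exp(C(n-\iota)^3)\gamma(\II)$.

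Third, by convexity,
\[
\exp\Big(C\sum_{j<\iota}e^{j-\iota}Z_j\Big)\le1+\sum_{j<\iota}2^{j-\iota}\exp\big(C(2/e)^{\iota-j}Z_j\big).
\]
If $j$ is not huge and $0\le\theta\ll1$, then $e^{\theta Z_j}\le4\sum_{q\le K_j}(\theta Z_j)^{2q}/(2q)!$. By Lemma \ref{lem:paths}(c), each such factor contributes at most $Ce^{C\theta d_j^2}$ to the expectation. Since $(2/e)^{\iota-j}d_j^2\ll(n-\iota)^2$, we get
\[
\EE\big[\one_{\II(h)}\Phi_1^{3A};\ \text{no }j<\iota\text{ is huge}\big]\ll\exp\big(C(n-J)^3+C(n-\iota)^2\big)\gamma(\II).
\]
We combine the three estimates by H\"older's inequality, using $\PP(\II(h))\ll\gamma(\II)$ in place of the first when $\iota=N+1$. Summing over $\iota$ proves the lemma.
\end{proof}

The second part of the next lemma is what produces a common point.

\begin{lemma}\label{lem:local}
Let $\II=(I_j)_{r<j\le J}$ and $|h|\le1$, and put $f(z)=(LM_{\le J})(\half+\ii(\tau+h)+ze^{-n})$.
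\begin{enumerate}[(a)]
\item We have $\EE[\one_{\II(h)}\max_{-1\le x\le1}|f(\ii x)|^A]\ll_r\exp(C(n-J)^3)\gamma(\II)$.
\item Let $J=N$ and $\epsilon>0$. There is $K=K(r,\epsilon)$ such that
\[
\PP\big(\II(h),\ \meas\{x\in[-1,1]:|f(\ii x)|<e^{-K}\}\ge\epsilon\big)\ll\gamma(\II)/r.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\ge1$ be fixed, let $|z|\le2R$, and put $s_0=\half+\ii(\tau+h)+ze^{-n}$. The function $LM_{\le J}$ has polynomial growth in vertical strips. Hence, if $B$ is a large constant,
\[
f(z)=\frac1{2\pi\ii}\int_{(1/4)}(LM_{\le J})(s_0+w)\,\frac{T^{Bw}-T^{-Bw}}w\,\Psi(e^nw)\,dw+O(T^{-1}).
\]
Indeed, the term $T^{-Bw}$ is negligible, and for the term $T^{Bw}$ we move to $\Re w=-1/4$. The full integrand is regular at $w=0$, so we may move the integral to the line $\Re(s_0+w)=\half$. This gives
\begin{equation}\label{sup}
\max_{|z|\le2R}|f(z)|\ll_R\|f\|+T^{-1},\qquad\|f\|:=\int_{|x|\le\sqrt T}|f(\ii x)|e^{-|x|^{1/3}}dx.
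\end{equation}
Part (a) now follows from Jensen's inequality and Lemma \ref{lem:moment}.

For (b), let $s=\half+\ii(\tau+h)$, and let $c(m)$ be the Dirichlet coefficients of $LM_{\le N}$. Moving the contour to the right, past a possible pole with negligible residue, we find
\begin{equation}\label{avg}
\frac1{2\pi}\int_{\mathbb R}f(\ii e^rx)\Psi(\ii x)\,dx=V+O(T^{-1}),\qquad V=\sum_m\frac{c(m)}{m^s}\psi(e^{-N}\log m).
\end{equation}
Only $m\le\exp(e^N)$ occur in $V$, and for these $c(m)$ is also the coefficient of $\prod_j\mathcal L_jM_j$. Thus
\[
V-\psi(0)=\frac1{2\pi}\int_{\mathbb R}\Big(\prod_{r<j\le N}(\mathcal L_jM_j)(s+\ii xe^{-N})-1\Big)\Psi(\ii x)\,dx.
\]
By \eqref{expZ} and \eqref{moll}, each $\mathcal L_jM_j-1$ has $L^2$ norm $\ll e^{j-n}$ under $\EX_\II$, uniformly in $x$. By independence, $\EX_\II|V-\psi(0)|^2\ll e^{-2r}$. Using \eqref{condtransfer} and Lemma \ref{lem:moment}, we conclude that on $\II(h)$, outside an event of probability $O(\gamma(\II)/r)$, we have
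\[
|V|\ge\psi(0)/2\qquad\text{and}\qquad\|f\|\ll_r1.
\]

Suppose that both hold. By the decay of $\Psi$, there is $R=R(r)\ge1$ such that the range $|e^rx|>R$ contributes at most $\psi(0)/4$ to \eqref{avg}. Hence $\max_{|x|\le R}|f(\ii x)|\gg1$. Also $f\ll_r1$ on $|z|\le2R$, by \eqref{sup}. By Montel's theorem, the holomorphic functions on $|z|<2R$ satisfying these two bounds form a compact family which does not contain $0$. Each of them has only finitely many zeros on $[-\ii,\ii]$. Therefore $\meas\{x\in[-1,1]:|f(\ii x)|<e^{-K}\}$ tends to $0$ as $K\to\infty$, uniformly over the family.
\end{proof}

Our last lemma concerns Gaussian walks. Put $\beta=1-\lambda(\log n)/n$, so that $\beta n=m_k(T)+O(1)$.

\begin{lemma}\label{lem:gauss}
Let $G_1,\dots,G_\ell$ be independent with law $\gamma$, where $1\le\ell\le n$. Put
\[
S_j=G_1+\dots+G_j,\qquad W_j=v\cdot S_j-\beta j,\qquad U_j=S_j-(v\cdot S_j)v,\qquad\phi_j=\min(j,\ell-j)^{1/10}.
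\]
\begin{enumerate}[(a)]
\item Let $a\ge0$, $R\ge1$ and $x\in\mathbb R$. The probability that $W_j\le a+2\phi_j$ for all $j$, that $W_\ell\in[x,x+1]$, and that $|U_\ell|\le R$ is
\[
\ll e^{-\ell-2\beta x}(1+a+|x|)^2R^{k-1}.
\]
\item Let $\ell=N-r$. There is a constant $a_0$, independent of $r$, such that with probability $\gg e^{-\ell}$ we have $W_j\le a_0-\phi_j$ and $|G_j|\le d_{j+r}^2$ for all $j$, together with $W_\ell\ge0$ and $|U_\ell|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We change the measure so that the $G_j$ have mean $\beta v$. The old measure has density $\exp(-2\beta W_\ell-\beta^2\ell)$ with respect to the new one. Since $(\log x)/x$ is eventually decreasing, we have $e^{-\beta^2\ell}\ll e^{-\ell}\ell^{2\lambda}$, and the two sides are comparable when $\ell=N-r$. Note that $2\lambda=\frac32+\frac{k-1}2$.

Under the new measure, $W$ and $U$ are independent centred Gaussian walks. The probability that $U_\ell$ lies in a given ball of radius $R$ is $\ll(R/\sqrt\ell)^{k-1}$. The classical ballot estimate (see \cite[Appendix A]{Sh}) states that for $a,b\ge0$,
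\begin{equation}\label{ballot}
\Pr\big(W_j\le a\text{ for all }j\le\ell,\ W_\ell\in[a-b-1,a-b]\big)\ll(1+a)(1+b)\ell^{-3/2}.
\end{equation}
This remains true when the barrier $a$ is replaced by $a+2\phi_j$. Indeed, suppose that the maximum of the walk is attained at time $j$ and lies in $(a+u,a+u+1]$, where $0\le u\le2\phi_j$ is an integer. Applying \eqref{ballot} before and after $j$, we see that these paths contribute
\[
\ll(1+a)(1+b)\sum_{0<j<\ell}\phi_j^3\,(j(\ell-j))^{-3/2}\ll(1+a)(1+b)\ell^{-3/2}.
\]
This proves (a).

For (b), consider the event that $W_j\le1$ for all $j$, $W_\ell\ge0$ and $|U_\ell|\le1$. By the reflection principle for Brownian motion, its new probability is $\gg\ell^{-2\lambda}$. On this event, $W_j>a_0-\phi_j$ is possible only if $\phi_j>a_0-1$. By \eqref{ballot}, applied before and after $j$, such paths contribute
\[
\ll\ell^{-(k-1)/2}\sum_{\phi_j>a_0-1}\phi_j^3\,(j(\ell-j))^{-3/2}\ll a_0^{-2}\ell^{-2\lambda}.
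\]
Next consider the paths with $|G_j|>d^2$, where $d=d_{j+r}$. Condition on the steps in the shorter of the ranges $[1,j]$ and $[j,\ell]$. There are at most $d$ of them; let $w$ be their contribution to $W_\ell$. By \eqref{ballot}, the conditional probability of our event is $\ll(1+|w|)\ell^{-2\lambda}$. So these paths contribute $\ll e^{-cd^4}\ell^{-2\lambda}$, and the sum over $j$ is $\ll e^{-r}\ell^{-2\lambda}$. Taking $a_0$ and $r$ large proves (b).
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

For a sequence of steps $(x_j)_{r<j\le J}$ in $\mathbb R^k$, we now write
\[
S_j=x_{r+1}+\dots+x_j,\qquad W_j=v\cdot S_j-\beta(j-r),\qquad U_j=S_j-(v\cdot S_j)v.
\]
The \emph{path of $h$} is the one with $x_j=Y_j(\tau+h)$. Two paths in the same sequence of cells stay within distance $1$ of each other. Hence, if we sum $\gamma(\II)$ over all $\II$ containing a path with given bounds for the $W_j$ and $U_j$, the result is at most the Gaussian probability of the same bounds relaxed by $1$. We use this without further comment.

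\subsection*{The lower bound}
Put $\phi_j=\min(j-r,N-j)^{1/10}$, so that $d_j=r+\phi_j^{10}$. Let $\mathcal G$ be the set of sequences $\II=(I_j)_{r<j\le N}$ which contain a path with
\[
W_j\le a_0-\phi_j\quad(r<j\le N),\qquad W_N\ge0,\qquad|U_N|\le1.
\]
By Lemma \ref{lem:gauss}, we have $\pi:=\sum_{\II\in\mathcal G}\gamma(\II)\asymp e^{r-N}$. Let $\mathcal E(h)$ be the union of the events $\II(h)$ over $\II\in\mathcal G$. Let $\mathcal N$ be the measure of the set of $h\in[-\half,\half]$ for which $\mathcal E(h)$ holds. Lemma \ref{lem:paths}(a) gives $\EE\mathcal N=(1+O(1/r))\pi$.

For the second moment, given $h$ and $h'$, let $b$ be the largest $j\in(r,N]$ with $|h-h'|<d_j^7e^{-j}$. If there is no such $j$, then Lemma \ref{lem:paths}(b) gives
\[
\PP(\mathcal E(h)\cap\mathcal E(h'))\le(1+O(1/r))\pi^2.
\]
Otherwise the same lemma bounds this probability by $O(\pi\pi_b)$. Here $\pi_b$ is the sum of $\gamma(\II')$ over the distinct final segments $\II'=(I_j)_{b<j\le N}$ of members of $\mathcal G$.

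A path in a member of $\mathcal G$ has $W_N-W_b\ge\phi_b-O(1)$. It also has $W_b,U_b\ll d_b^3$, as we see by adding up its steps from the nearer end. We apply Lemma \ref{lem:gauss}(a) to the steps after time $b$, with $a,R\ll d_b^3$, and sum over $x\ge\phi_b-O(1)$. This gives
\[
\pi_b\ll d_b^C\,e^{b-N-\phi_b},
\]
which is also trivially true for $b=N$. The pairs $(h,h')$ with a given $b$ have measure $\ll d_b^7e^{-b}$. Altogether they contribute
\[
\ll\pi e^{-N}\sum_bd_b^Ce^{-\phi_b}\ll r^Ce^{-r}\pi^2
\]
to $\EE\mathcal N^2$. Thus $\mathcal N$ has variance $O(\pi^2/r)$, and $\mathcal N\ge\pi/2$ with probability $1-O(1/r)$.

We now pass to the $L$-functions. Let $\epsilon$ be the reciprocal of the number of components, and let $K$ be as in Lemma \ref{lem:local}(b), large enough for every component. Call $h$ \emph{bad} if $Z_j(\tau+h)>d_j^3$ for some $j$, or if for some component the set in Lemma \ref{lem:local}(b) has measure at least $\epsilon$. By that lemma, and by Lemma \ref{lem:paths}(c) with a single $q_j$ equal to $1$,
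\[
\PP(\II(h),\ h\text{ is bad})\ll\gamma(\II)\Big(\frac1r+\sum_jd_j^{-2}\Big)\ll\frac{\gamma(\II)}r.
\]
So the bad $h$ for which $\mathcal E(h)$ holds have expected measure $O(\pi/r)$. By Markov's inequality and \eqref{powers}, with probability $1-O(1/r)$ we have $R^*\le r$, and there is an $h\in[-\half,\half]$ which satisfies $\mathcal E(h)$ and is not bad.

For this $h$, the exceptional sets of all the components cannot cover $[-1,1]$. Hence there is a single point $s=\half+\ii(\tau+h+xe^{-n})$ with $|x|\le1$ at which $|LM_{\le N}(s)|\ge e^{-K}$ for every component. By \eqref{cont} and \eqref{moll},
\[
-\log|M_{\le N}(s)|=\sum_{r<j\le N}\Re P_j(\half+\ii\tau+\ii h)+O_r(1).
\]
The path of $h$ satisfies $S_N=\beta nv+O(r)$. Adding over the components of $L_i$, we obtain
\[
\log|L_i(s)|\ge\sqrt{\kappa_i}\,S_{N,i}-O_r(1)=\alpha_im_k(T)-O_r(1)\qquad(1\le i\le k).
\]
Therefore $\mathcal M(\tau)\ge m_k(T)-O_r(1)$ with probability $1-O(1/r)$. Since $r$ is arbitrary, \eqref{lower} follows.

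\subsection*{The upper bound}
In the case of Theorem \ref{thm1} we now assume that $\varsigma<2$. Let $y\ge1$ be fixed. We say that $h$ is \emph{regular up to $J$} if $Z_j(\tau+h)\le d_j^2$ for all $r<j\le J$. Lemma \ref{lem:paths}(c), with $q_j$ a small multiple of $d_j^4$, gives
\begin{equation}\label{irreg}
\PP\big(\II(h),\ Z_j(\tau+h)>d_j^2/3\big)\ll e^{-cd_j^4}\gamma(\II)\qquad\text{for }\II=(I_l)_{r<l\le J}\text{ and }j>J.
\end{equation}
We apply this with $J=r$ on a grid of spacing $e^{-j}$, for each $j\le n/2$. Together with \eqref{powers}, it shows that with probability $1-O(1/r)$,
\begin{equation}\label{good}
R^*\le r\quad\text{and every }h\in[-1,1]\text{ is regular up to }\lfloor n/2\rfloor.
\end{equation}

We next claim that, with probability $1-O_r(e^{-y})$,
\begin{equation}\label{barrier}
W_J\le y+d_J^{1/10}+k\log(2+|U_J|)
\end{equation}
holds for all $J\le N$ and for the paths of all $h\in[-1,1]$ that are regular up to $J$.

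For such a path we have $|U_j|\le|U_J|+d_j^3$ for $j\le J$. This follows by adding the steps up to $j$ if $j\le n/2$, and the steps after $j$ otherwise. Also $d_j\le d_J+\min(j-r,J-j)$, and $k\log(1+d_j^3)\le d_j^{1/10}$ since $r$ is large. So if the path satisfies \eqref{barrier} at all times before $J$, then
\begin{equation}\label{flat}
W_j\le y+k\log(2+|U_J|)+Cd_J^2+2\min(j-r,J-j)^{1/10}\qquad(r<j\le J).
\end{equation}
The term $Cd_J^2$ also accounts for the last step.

Suppose that $J$ is the first time at which the path of some $h$, regular up to $J$, violates \eqref{barrier}. Let $h_0$ be the nearest point to $h$ in a grid of spacing $e^{-J}d_J^{-3}$ in $[-1,1]$. By \eqref{cont}, the sum of the differences between the steps of $h$ and of $h_0$ up to time $J$ is at most $1$. In particular, the steps of $h_0$ lie in cells. Let $R$ be the power of $2$ with $R/2<2+|U_J|\le R$. The path of $h_0$ satisfies \eqref{flat} up to $O(1)$, and it has $W_J\ge x_0$, where $x_0=y+d_J^{1/10}+k\log R-O(1)$. By Lemmas \ref{lem:paths}(a) and \ref{lem:gauss}(a), the probability that this happens for some $J$, $h_0$ and $R$ is
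\[
\ll\sum_Je^Jd_J^3\sum_R\sum_{x\ge x_0-1}e^{r-J-2\beta x}(|x|+d_J)^CR^{k-1}
\ll e^{r-y}\sum_Jd_J^Ce^{-d_J^{1/10}}\sum_R\frac1R\ll e^{r-y},
\]
where $x$ runs over integers. This proves the claim.

Assume now \eqref{good} and \eqref{barrier}, and suppose that $\mathcal M(\tau)\ge\beta n+y$, the maximum being attained at $h^*$. Let $h$ be the nearest point to $h^*$ in a grid of spacing $e^{-n}$ in $[-1,1]$. Let $J\le N$ be the largest index up to which $h$ is regular. Then $J\ge\lfloor n/2\rfloor$; put $d=n-J$. The path of $h$ up to time $J$ satisfies \eqref{flat} and lies in some sequence of cells $\II$. Let $\Delta=\Delta(\II)\ge0$ be the least integer such that all paths in $\II$ satisfy
\begin{equation}\label{deficit}
S_{J,i}\ge v_i(\beta n+y)-\sqrt{\kappa_i}\,\Delta\qquad(1\le i\le k).
\end{equation}

We first estimate the total mass of the sequences $\II$ with given $J$ and $\Delta$. By \eqref{deficit}, we have $W_J=y-\varsigma\Delta+x$ for some $x\ge0$. The differences between the two sides of \eqref{deficit} form a vector with non-negative coordinates whose scalar product with $v$ is at most $x$. Since all the $v_i$ are positive, this gives $U_J\ll x+\Delta$. By \eqref{flat} and Lemma \ref{lem:gauss}(a), summed over unit intervals for $x$, we obtain
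\begin{equation}\label{mass}
\sum_{\II}\gamma(\II)\ll_rd^C(1+\Delta)^C\,e^{-J-y+2\varsigma\Delta}.
\end{equation}

On the other hand, the deficit $\Delta$ has to be made up by the mollified $L$-functions. Put $s^*=\half+\ii(\tau+h^*)$. By regularity, \eqref{cont}, \eqref{moll} and \eqref{good},
\[
\log|L_i(s^*)|=\sqrt{\kappa_i}\,S_{J,i}+\sum_L\log|LM_{\le J}(s^*)|+O_r(1),
\]
where the sum is over the components of $L_i$. If $\Delta\ge1$, then by the minimality of $\Delta$ this sum is at least $\kappa_i\Delta-O_r(1)$ for some $i$. In Theorem \ref{thm1} the sum has $\kappa_i$ terms, and in Theorem \ref{thm2} it has one. Put $A'=4$ in the first case and $A'=A\min_i\kappa_i$ in the second, so that $A'>2\varsigma$.

By Lemma \ref{lem:local}(a), for given $h$, $J$ and $\II$, the event under consideration has probability $\ll_r\exp(Cd^3-A'\Delta)\gamma(\II)$. This also holds for $\Delta=0$, by Lemma \ref{lem:paths}(a). If $J<N$, then $Z_{J+1}(\tau+h)>d_{J+1}^2$ and $d_{J+1}=d-1$. So by \eqref{irreg} the same probability is $\ll_re^{-cd^4}\gamma(\II)$. This is trivially true for $J=N$ as well, because then $d=r$. Fix $A''\in(2\varsigma,A')$. A weighted geometric mean of the two bounds is
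\[
\ll_r\exp(-cd^4-A''\Delta)\gamma(\II).
\]
We sum this over $\II$ by \eqref{mass}, and then over $\Delta$, over $J$ and over the $O(e^n)$ grid points. This gives
\[
\PP(\mathcal M(\tau)\ge\beta n+y)\le\frac Cr+O_r\bigg(e^{-y}+e^{-y}\sum_{d\ge r}d^Ce^{d-cd^4}\sum_{\Delta\ge0}(1+\Delta)^Ce^{(2\varsigma-A'')\Delta}\bigg).
\]
Both series converge. Letting $T\to\infty$, then $y\to\infty$, and finally $r\to\infty$, we obtain \eqref{upper}. This completes the proofs of Theorems \ref{thm1} and \ref{thm2}. \qed

\begin{thebibliography}{99}

\bibitem{AP} C. Aistleitner and \L. Pa\'nkowski, \emph{Large values of $L$-functions from the Selberg class}, J. Math. Anal. Appl. \textbf{446} (2017), 345--364.

\bibitem{ABBRS} L.-P. Arguin, D. Belius, P. Bourgade, M. Radziwi\l\l\ and K. Soundararajan, \emph{Maximum of the Riemann zeta function on a short interval of the critical line}, Comm. Pure Appl. Math. \textbf{72} (2019), 500--535.

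\bibitem{ABR1} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, \emph{The Fyodorov--Hiary--Keating conjecture. I}, arXiv:2007.00988.

\bibitem{ABR2} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, \emph{The Fyodorov--Hiary--Keating conjecture. II}, arXiv:2307.00982.

\bibitem{BCR} S. Bettin, V. Chandee and M. Radziwi\l\l, \emph{The mean square of the product of the Riemann zeta-function with Dirichlet polynomials}, J. Reine Angew. Math. \textbf{729} (2017), 51--79.

\bibitem{BCMZ} J. Blanchet, W. Cai, S. Mohanty and Z. Zhang, \emph{On the first passage times of branching random walks in $\mathbb R^d$}, arXiv:2404.09064.

\bibitem{BZ} J. Blanchet and Z. Zhang, \emph{Tightness analysis of first passage times of $d$-dimensional branching random walk}, arXiv:2410.02635.

\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. \textbf{80} (1995), 821--862.

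\bibitem{BS} A. Bondarenko and K. Seip, \emph{Large greatest common divisor sums and extreme values of the Riemann zeta function}, Duke Math. J. \textbf{166} (2017), 1685--1701.

\bibitem{Ch} V. Chandee, \emph{Explicit upper bounds for $L$-functions on the critical line}, Proc. Amer. Math. Soc. \textbf{137} (2009), 4049--4063.

\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary and J. P. Keating, \emph{Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function}, Phys. Rev. Lett. \textbf{108} (2012), 170601.

\bibitem{Hag} M. V. Hagen, \emph{Sharp unconditional moment bounds for products of $L$-functions}, arXiv:2609.11619.

\bibitem{Ha1} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{Ha2} A. J. Harper, \emph{On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture}, arXiv:1906.05783.

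\bibitem{HL} W. Heap and J. Li, \emph{Simultaneous extreme values of zeta and $L$-functions}, Math. Ann. \textbf{390} (2024).

\bibitem{IL} S. Inoue and J. Li, \emph{Simultaneous large values and dependence of Dirichlet $L$-functions in the critical strip}, preprint (2022).

\bibitem{MPV} K. Mahatab, \L. Pa\'nkowski and A. Vatwani, \emph{Joint extreme values of $L$-functions}, Math. Z. \textbf{302} (2022), 1177--1190.

\bibitem{Mo} H. L. Montgomery, \emph{Extreme values of the Riemann zeta function}, Comment. Math. Helv. \textbf{52} (1977), 511--518.

\bibitem{Na} J. Najnudel, \emph{On the extreme values of the Riemann zeta function on random intervals of the critical line}, Probab. Theory Related Fields \textbf{172} (2018), 387--452.

\bibitem{Sh} Z. Shi, \emph{Branching random walks}, Lecture Notes in Math. 2151, Springer, 2015.

\bibitem{So1} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.

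\bibitem{So2} K. Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. (2) \textbf{170} (2009), 981--993.

\bibitem{Sou} A. Sourmelidis, \emph{Joint extreme values of $L$-functions on and off the critical line}, arXiv:2605.03665.

\bibitem{St} J. Steuding, \emph{Value-distribution of $L$-functions}, Lecture Notes in Math. 1877, Springer, 2007.

\bibitem{Wu} X. Wu, \emph{The twisted mean square and critical zeros of Dirichlet $L$-functions}, Math. Z. \textbf{293} (2019), 825--865; arXiv:1802.09704.

\end{thebibliography}

\end{document}
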